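\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\sol}{\mathrm{SOL}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\ds}{ds}

\title{A Superlinear Barrier for Approximating Knapsack\\ from $(\min,+)$-Matrix Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\tilde O(n+\eps^{-2})$-time approximation schemes for \emph{Knapsack} were considered optimal because of the $(\min,+)$-convolution hypothesis. That hypothesis was refuted in 2026, which raises the question of whether $\tilde O(n+1/\eps)$ time is possible.\footnote{$\tilde O(f)$ denotes $O(f\cdot\poly\log f)$.} We give evidence that it is not, by reducing $(\min,+)$-matrix product to $(\min,+)$-convolution. The standard reduction goes the other way.

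We deterministically reduce an $N\times N^{0.28}\times N$ product to $O(\log^2N)$ convolutions of length $O(N^2\log N)$, which is the size of the output up to logarithmic factors. We reduce a square product to $O(\log N)$ convolutions of length $O(N^{2.4885})$. Hence a near-linear approximation scheme for Knapsack, or even for Subset Sum, would find a minimum-weight triangle in $O(N^{2.489})$ time, and in near-linear time when one of the three vertex classes has size $N^{0.28}$. If the scheme handles all capacities at once, it would solve All-Pairs Shortest Paths in $O(N^{2.489})$ time. The lower bound is conditional and does not match the best upper bound.
\end{abstract}

\section{Introduction}

A Knapsack instance consists of $n$ items, each with a profit and a weight, and a capacity $W$. The goal is to find the most profitable set of items whose total weight is at most $W$. The problem is NP-hard, but its optimum can be approximated within a factor $1-\eps$ in time polynomial in $n$ and $1/\eps$. The degree of this polynomial has been studied for fifty years, starting with Ibarra and Kim \cite{IK75}.

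Mao \cite{Mao24} and, independently, Chen, Lian, Mao and Zhang \cite{CLMZ24} reached $\tilde O(n+\eps^{-2})$ time. This appeared to settle the question, because an $O((n+1/\eps)^{2-\delta})$-time scheme gives a truly subquadratic algorithm for $(\min,+)$-convolution \cite{CMWW19,KPS17}. Bringmann and Nakos \cite{BN21} proved the same lower bound for Subset Sum, the special case in which profits equal weights.

In 2026, Alman and Vassilevska Williams \cite{AV26} refuted the 3SUM and APSP hypotheses, and with them the $(\min,+)$-convolution hypothesis. Better exponents followed \cite{CIMY26,Zhou26}, and Chen, Lian, Mao and Zhang \cite{CLMZ26} transferred the savings to Knapsack. The quadratic lower bound is therefore false. The lower bound that follows from Abboud, Bringmann, Hermelin and Shabtay \cite{ABHS19} is only linear in $1/\eps$, and its hypothesis is also reported to be false \cite{OpenAI26a}. Table~\ref{table:bounds} summarizes the situation. Neither bound now gives a reason to doubt that Knapsack has an $\tilde O(n+1/\eps)$-time scheme.

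\begin{table}[ht]
\centering
\caption{Conditional lower bounds for approximating Knapsack}
\label{table:bounds}
\small
\begin{tabular}{l|l|l}
\hline\hline
Time that is ruled out & Assumption & Source\\ \hline
$(n+1/\eps)^{2-\delta}$ & $(\min,+)$-convolution hypothesis (refuted) & \cite{CMWW19,KPS17}\\
$\poly(n)/\eps^{1-\delta}$ & SETH (reported false) & \cite{ABHS19}\\
$\tilde O(n+1/\eps)$ & no $\tilde O(N^2)$ time for Min-Triangle$(N,N^{0.28},N)$ & \textbf{This work}\\
$\tilde O((n+1/\eps)^{\tau/2.489})$ & no $O(N^{\tau})$ time for Min-Triangle$(N,N,N)$ & \textbf{This work}\\
\hline\hline
\end{tabular}
\end{table}

A natural source of evidence is the $(\min,+)$-product of matrices, together with its relatives All-Pairs Shortest Paths (APSP) and minimum-weight triangle. These problems are now subcubic, but no algorithm is known to come near $N^{2.5}$ time. Nor is it known, for any constant $\beta>0$, how to compute an $N\times N^\beta\times N$ product in $N^{2+o(1)}$ time.

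The difficulty is the direction of the reduction. Bremner et al.\ \cite{BCD14} reduced convolution to matrix product. The obvious reduction in the other direction needs arrays of length $N^3$, so it yields nothing even if convolution takes linear time. We are not aware of an earlier reduction that does polynomially better. We prove the following.

\begin{theorem}\label{theo:conv}
Consider the $(\min,+)$-product of an $N\times N^\beta$ matrix and an $N^\beta\times N$ matrix with polynomially bounded integer entries. It reduces deterministically to
\begin{enumerate}
\item[(a)] $O(\log^2N)$ instances of $(\min,+)$-convolution of length $O(N^2\log N)$, if $\beta\le0.28$;
\item[(b)] $O(\log N)$ instances of length $O(N^{\mu(2+\beta)})$, if $0.61\le\beta\le1$. Here $\mu=\log12/\log20<0.8295$.
\end{enumerate}
The finite entries of these instances are polynomially bounded, and the reduction takes time near-linear in their length.
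\end{theorem}

Part (a) loses nothing in the exponent, since the product has $N^2$ entries. For square matrices, part (b) gives length $O(N^{2.4885})$. The consequence for Knapsack is our main result.

\begin{theorem}\label{theo:main}
Let $c\ge1$. Suppose that Knapsack, or even Subset Sum, can be $(1-\eps)$-approximated in $\tilde O((n+1/\eps)^c)$ time. Then
\begin{enumerate}
\item[(a)] Min-Triangle$(N,N^{0.28},N)$ can be solved in $\tilde O(N^{2c})$ time, and
\item[(b)] Min-Triangle$(N,N,N)$ can be solved in $O(N^{2.489c})$ time.
\end{enumerate}
If the whole profit function of a Knapsack instance can be $(1-\eps)$-approximated in that time, then the same bounds hold for $(\min,+)$-products of these two shapes, and APSP can be solved in $O(N^{2.489c})$ time.
\end{theorem}

We have not determined the exponent of Knapsack approximation, and we do not improve its upper bound. Theorem~\ref{theo:main} beats brute force only for $c$ below about $1.2$. For example, if minimum-weight triangle needs $N^{2.9-o(1)}$ time, then $c\ge1.16$.

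\section{Technical Overview}

\subsection{Problem Statement}
We want to compute $\min_k(X[i,k]+Y[k,j])$ for all $i,j$ by one convolution. We give every entry of $X$, every entry of $Y$ and every output a \emph{position}, so that the positions of $X[i,k]$ and $Y[k,j]$ add up to the position of output $(i,j)$. If the arrays are short, many unintended triples of positions add up as well.

We remove these triples with \emph{penalties}. Each entry and each output receives an integer. The three integers must sum to zero on an intended triple, and to a positive number on an unintended triple whose positions add up. After we add a large multiple of the penalties to the data, no unintended triple can attain a minimum. In algebraic complexity, such a system of penalties is called a combinatorial degeneration \cite{Str87}. Fast matrix multiplication also uses cancellation and recursion on tensor rank. Neither is available here, so the whole saving has to come from a single packing.

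\subsection{Packing Many Products into One Convolution}

\paragraph{Warm-up: two outer products.}
Take as output positions the $81$ two-digit decimal numbers with no zero digit. One $9\times1\times9$ product puts its rows at $10,20,\dots,90$ and its columns at $1,2,\dots,9$. A second product does the opposite. Now add a row of one product to a column of the other. We get a sum like $30+40=70$, which is not an output position, or a sum like $7+8=15$, which involves a carry. Carries are easy to penalize: the digit sums of the summands exceed the digit sum of the result exactly when a carry occurs.

With $t$ digits in base $q+1$, any half of the digits can be given to the rows. This places $M=\binom{t}{t/2}$ outer products in length $(q+1)^t$. However, they all write to the same $q^t$ output positions.

\paragraph{Separating the outputs.}
Number the products $h=1,\dots,M$, and append a tag to each position. The outputs of product $h$ get tag $h$. This multiplies the length by $O(M)$, and it also makes room for an inner index $k\in[M]$: an entry of $X$ gets tag $k$, and an entry of $Y$ gets tag $h-k$. Entries with different inner indices $k,k'$ now land on an output of the wrong product $g=h+k-k'$. The identity
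\[
(g-h)^2=(-2hk)+(2hk'-h^2)+g^2
\]
gives a penalty that removes them, because each of the three terms depends on only one member of the triple.

We have multiplied the length by $O(M)$ and the number of useful triples by $M$. There are now $M$ independent products with about $(4q)^t$ triples in total, in length about $(2q+2)^t$. For $q=5$ this is $20^t$ against $12^t$, which gives Theorem~\ref{theo:conv}(b).

\paragraph{Removing the loss.}
Positions that contain a zero digit are still wasted, and they are almost all of the positions. For Theorem~\ref{theo:conv}(a) we let a $1/(q+1)$ fraction of the digits be zero. The digits used by a row then no longer determine the digits used by a column. We restore this property by hashing, and we enforce the hash with one more quadratic penalty.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. We work on a word RAM. All integers are polynomially bounded in the size of the instance, which for Knapsack means in $n+1/\eps$. An assumed running time is required to hold for every fixed polynomial bound. Our reductions are deterministic. If the assumed algorithm is randomized with bounded error, then so is the resulting one, by the usual repetition.

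\subsection{Problem Statements}
The \emph{$(\min,+)$-product} of an $a\times b$ matrix $X$ and a $b\times a$ matrix $Y$ is
\[
(X\star Y)[i,j]=\min_{k}\,(X[i,k]+Y[k,j]).
\]
In \emph{Min-Triangle}$(a,b,a)$ we are also given an $a\times a$ matrix $Z$, and we must compute $\min_{i,j,k}(X[i,k]+Y[k,j]+Z[i,j])$. By shifting, we assume that all matrix entries lie in $\{0,\dots,U\}$. Infinite entries can be replaced by large finite ones.

Let $A,B$ be arrays indexed by $0,\dots,L-1$, with entries in $\mathbb Z\cup\{\infty\}$. Their \emph{$(\min,+)$-convolution} is
\[
(A\oplus B)[p]=\min_{0\le p'\le p}\,(A[p']+B[p-p']),\qquad 0\le p<L.
\]
Given a third array $C$, the \emph{three-array minimum} is $\min_p((A\oplus B)[p]+C[p])$.

\subsection{Knapsack and Profit Functions}
The \emph{profit function} $f(x)$ of a set of items is the largest profit of a subset of weight at most $x$. Thus $\opt=f(W)$. A $(1-\eps)$-approximation algorithm returns a number $\sol$ with $(1-\eps)\opt\le\sol\le\opt$. It approximates \emph{the whole profit function} if it lists the steps of a nondecreasing step function $\tilde f$ with $(1-\eps)f\le\tilde f\le f$ on $[0,W]$. Such step functions are the basic objects in the algorithms of \cite{Chan18,Mao24}.

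\section{Summary of Previous Techniques}

\subsection{Known Lemmas}
The last step from arrays to Knapsack is a variant of the reductions in \cite{CMWW19,KPS17,BN21}. We need a form with no loss in the exponent, and we prove it in Appendix~\ref{app:knap}.

\begin{lemma}\label{lemma:knap}
Consider arrays of length $L$ whose finite entries are polynomially bounded.
\begin{enumerate}
\item[(i)] The three-array minimum can be computed by $O(\log L)$ calls to a $(1-\eps)$-approximation algorithm for Subset Sum.
\item[(ii)] The $(\min,+)$-convolution can be computed from a $(1-\eps)$-approximation of one profit function.
\end{enumerate}
In both cases $n+1/\eps=\Theta(L)$, all integers are polynomially bounded, and the additional time is $\tilde O(L)$.
\end{lemma}

We also use the standard fact that APSP in a graph without negative cycles reduces to $O(\log N)$ square $(\min,+)$-products.

\subsection{Ideas from Fast Matrix Multiplication}
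The ingredients of our packing come from algebraic complexity theory.
\begin{itemize}
\item Splitting nonzero digits between rows and columns is the structure of the tensor in Strassen's laser method \cite{Str87}. It is also the two-families construction of Cohn, Kleinberg, Szegedy and Umans \cite{CKSU05}. Quadratic penalties appear in \cite{Str87} as well.
\item Thinning a set of patterns with a linear hash is due to Coppersmith and Winograd \cite{CW90}. Choosing the proportions so that no output positions are wasted is the idea behind Coppersmith's rectangular algorithms \cite{Cop97}.
\item The tags and the penalty $(g-h)^2$ are a $(\min,+)$ form of the separation step in OpenAI's bound $\omega\le9/4$ \cite{OpenAI26b}. We cite this step from memory.
\end{itemize}
Our contribution is to assemble these ideas into a reduction that never subtracts one partial result from another, and to apply it to Knapsack. The proofs of Theorems~\ref{theo:conv} and~\ref{theo:main} do not rely on any theorem from these papers.

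\section{Main Reduction}

\subsection{Definitions}

We pack $K$ independent products of shape $a\times b\times a$. Their left entries, right entries and outputs are indexed by three sets, which we regard as disjoint:
\[
\mathcal X=[K]\times[a]\times[b],\qquad
\mathcal Y=[K]\times[b]\times[a],\qquad
\mathcal Z=[K]\times[a]\times[a].
\]
A triple $(x,y,z)\in\mathcal X\times\mathcal Y\times\mathcal Z$ is \emph{matched} if it has the form $((h,i,k),(h,k,j),(h,i,j))$.

\begin{definition}[Packing]\label{def:packing}
A \emph{$(K,a,b)$-packing of length $L$} assigns to every $v\in\mathcal X\cup\mathcal Y\cup\mathcal Z$ a position $\pos(v)\in\{0,\dots,L-1\}$ and a penalty $\pen(v)\in\mathbb Z$, such that:
\begin{enumerate}
\item[(P1)] $\pos$ is injective on each of $\mathcal X$, $\mathcal Y$ and $\mathcal Z$.
\item[(P2)] Every matched triple satisfies $\pos(x)+\pos(y)=\pos(z)$ and $\pen(x)+\pen(y)+\pen(z)=0$.
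\item[(P3)] Every other triple with $\pos(x)+\pos(y)=\pos(z)$ satisfies $\pen(x)+\pen(y)+\pen(z)\ge1$.
\end{enumerate}
\end{definition}

Each product in our packings is described by the digits that its rows and its columns use.

\begin{definition}[Pattern family]\label{def:family}
Fix positive integers $t$ and $\sigma$. A \emph{pattern} is an ordered pair $(S,T)$ of disjoint subsets of $\{0,\dots,t-1\}$ with $|S|=|T|=\sigma$. Given nonnegative integers $r_0,\dots,r_{t-1}$, write $r(S)=\sum_{e\in S}r_e$, and call $r(S)-r(T)$ the \emph{difference} of the pattern. A set $\F$ of patterns is an \emph{$M$-family} if:
\begin{enumerate}
\item[(F1)] All members of $\F$ have the same difference $\Delta$.
\item[(F2)] If a pattern of difference $\Delta$ has the same first set or the same second set as a member of $\F$, then it equals that member.
\item[(F3)] At most $M$ members of $\F$ have the same union $S\cup T$.
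\end{enumerate}
\end{definition}

\subsection{Roadmap}

We need three lemmas. The first says that a packing is a reduction.

\begin{lemma}\label{lemma:use}
Suppose we have a $(K,a,b)$-packing of length $L$ with polynomially bounded penalties. With $\tilde O(L)$ additional time, $K$ products of shape $a\times b\times a$ reduce to one $(\min,+)$-convolution of length $L$. Likewise, the smallest of the answers to $K$ instances of Min-Triangle$(a,b,a)$ reduces to one three-array minimum of length $L$.
\end{lemma}

The second turns a pattern family into a packing.

\begin{lemma}\label{lemma:pack}
Let $\F$ be an $M$-family and let $q\ge1$ be an integer. There is an $(|\F|,q^\sigma,M)$-packing of length $L=3M(q+1)^t$. If all $r_e$ are polynomially bounded in $L$, then so are the penalties, and the packing can be built in $\tilde O(L)$ time.
\end{lemma}

The third supplies a large family whose patterns leave some digits unused.

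\begin{lemma}\label{lemma:family}
Let $s\ge1$, $t=15s$ and $\sigma=7s$. Put $n_1=\binom{15s}{7s}$, $n_0=\binom{15s}{s}$ and $M=\lceil n_1/n_0\rceil$. In deterministic $O(15^{t})$ time we can construct an $M$-family with at least $n_1/(64t^2)$ members and with all $r_e\le2^{O(s)}$.
\end{lemma}

We first derive the theorems from these lemmas.

\begin{proof}[Proof of Theorem~\ref{theo:conv}]
Suppose we have a $(K,a,b)$-packing. Cover the rows by $\lceil N/a\rceil$ lists of $a$ indices, and do the same for the columns. Cover the inner indices by $\lceil N^\beta/b\rceil$ lists of $b$ indices. A list may repeat an index, since this does not change a minimum. The product is now an entrywise minimum of
\[
Q=\lceil N/a\rceil^2\,\lceil N^\beta/b\rceil
\]
block products. By Lemma~\ref{lemma:use}, it can be computed with $\lceil Q/K\rceil$ convolutions. It remains to choose the packing.

\emph{Part (a).} Let $s$ be the least positive integer with $n_1\cdot14^{14s}\ge N^2$. This quantity grows by a bounded factor when $s$ increases by one. Hence it is $\Theta(N^2)$, and $t=15s=\Theta(\log N)$. Apply Lemma~\ref{lemma:family}, and then Lemma~\ref{lemma:pack} with $q=14$. We get
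\[
K\ge\frac{n_1}{64t^2},\qquad a=14^{7s},\qquad b=M,\qquad L=3M\cdot15^t.
\]
The largest of the $t+1$ terms of $15^t=\sum_j\binom tj14^{t-j}$ is the one with $j=s$. So $15^t\le(t+1)\,n_0\,14^{14s}$. Since $M\le2n_1/n_0$,
\[
L\le6(t+1)\,n_1\,14^{14s}=O(N^2\log N).
\]
Next we check that one list covers all inner indices. With $H$ the binary entropy function,
\begin{align*}
\lim_{s\to\infty}\tfrac1s\log_2M&=15\bigl(H(7/15)-H(1/15)\bigr)>9.65,\\
\lim_{s\to\infty}\tfrac1s\log_2N&=\tfrac12\bigl(15H(7/15)+14\log_214\bigr)<34.13.
\end{align*}
As $9.65/34.13>0.282$, we have $b\ge N^{0.28}$ for all large $N$. Finally $N/a\le\sqrt{n_1}$, so $Q\le4n_1$ and $\lceil Q/K\rceil=O(\log^2N)$.

\emph{Part (b).} Let $t$ be the least positive even integer with $20^t\ge N^{2+\beta}$. Let $\sigma=t/2$, let all $r_e$ be zero, and let $\F$ consist of all patterns. The two sets of a pattern are complements, so each determines the other. Hence $\F$ is an $M$-family with $M=|\F|=\binom t{t/2}=\Theta(2^t/\sqrt t)$. Lemma~\ref{lemma:pack} with $q=5$ gives
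\[
K=b=M,\qquad a=5^{t/2},\qquad L\le3\cdot12^t=O(N^{\mu(2+\beta)}).
\]
We have $a=O(N^{0.269(2+\beta)})=O(N)$ because $\beta\le1$. We have $b=O(N^{0.2314(2+\beta)})=O(N^\beta)$ because $\beta\ge0.61$. Therefore $Q=O(N^{2+\beta}/(5^tM))=O(4^t/M)$, and $\lceil Q/K\rceil=O(4^t/M^2)=O(\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Split the Min-Triangle instance into blocks as in the previous proof, and use the same packings. By Lemma~\ref{lemma:use}, we are left with polylogarithmically many three-array minima. Their length is $L=\tilde O(N^2)$ in case (a), and $L=O(N^{3\mu})=O(N^{2.4885})$ in case (b). By Lemma~\ref{lemma:knap}(i), each takes $\tilde O(L^c)$ time.

If we can approximate whole profit functions, then Lemma~\ref{lemma:knap}(ii) computes a convolution in $\tilde O(L^c)$ time. The bounds for products and for APSP follow from Theorem~\ref{theo:conv}.
\end{proof}

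The reduction also has a consequence for a problem without weights.

\begin{corollary}
If profit functions can be $(1-\eps)$-approximated in $\tilde O(n+1/\eps)$ time, then APSP in directed unweighted graphs can be solved in randomized $O(N^{2.42})$ time.
\end{corollary}
\begin{proof}
Zwick \cite{Zwi02} reduces this problem to $O(\log N)$ products. Each has shape $N\times\tilde O(N^\beta)\times N$ and finite entries $O(N^{1-\beta})$, for some $\beta\in[0,1]$. Such a product can be computed in $N^{1-\beta+\omega(\beta)+o(1)}$ time, where $\omega(\beta)$ is the exponent of ordinary $N\times N^\beta\times N$ matrix multiplication.

The function $\omega(\beta)$ is convex, with $\omega(0.321)=2$ and $\omega(1)<2.372$ \cite{VXXZ24}. For $\beta\ge0.909$, the exponent of this method is therefore at most $3-\beta+0.548(\beta-0.321)<2.414$. For $\beta\le0.909$, pad the inner dimension and use Theorem~\ref{theo:conv}(b) and Lemma~\ref{lemma:knap}(ii). The exponent is then at most $2.909\mu<2.414$.
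\end{proof}

\subsection{Proof of Lemmas \ref{lemma:use}, \ref{lemma:pack} and \ref{lemma:family}}

\begin{proof}[Proof of Lemma~\ref{lemma:use}]
Let the instances be $X_h,Y_h,Z_h$ for $h\in[K]$, with entries in $\{0,\dots,U\}$. Put $\Lambda=3U+1$. For $x=(h,i,k)$, $y=(h,k,j)$ and $z=(h,i,j)$, set
\begin{align*}
A[\pos(x)]&=X_h[i,k]+\Lambda\pen(x),\\
B[\pos(y)]&=Y_h[k,j]+\Lambda\pen(y),\\
C[\pos(z)]&=Z_h[i,j]+\Lambda\pen(z).
\end{align*}
All other array entries are $\infty$. By (P1), the arrays are well defined and the instances have $O(L)$ entries in total.

Fix $z=(h,i,j)$. The number $(A\oplus B)[\pos(z)]+\Lambda\pen(z)$ is a minimum over the pairs $(x,y)$ with $\pos(x)+\pos(y)=\pos(z)$. By (P2), every matched pair takes part, and it contributes $X_h[i,k]+Y_h[k,j]\le2U$. By (P3), every other pair contributes at least $\Lambda$. Hence
\[
(A\oplus B)[\pos(z)]+\Lambda\pen(z)=(X_h\star Y_h)[i,j].
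\]
This proves the first claim. Adding $Z_h[i,j]$ and minimizing over $z$ proves the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:pack}]
Index the products by the members $h=(S,T)$ of $\F$. Index rows and columns by $[q]^\sigma$, and inner indices by $[M]$. By (F3), we can give each member a number $\tau(h)\in[M]$ so that different members with the same union get different numbers.

For a set $S$ of size $\sigma$ and $i\in[q]^\sigma$, let $u(S,i)$ be the integer whose base-$(q+1)$ digits at the places in $S$ are the entries of $i$, in order, and whose other digits are zero. Its nonzero digits are exactly at $S$.

\emph{Positions.} For $h=(S,T)$, each element gets a \emph{body} and a \emph{tag}:
\[
\begin{array}{c|c|c}
\text{element}&\text{body}&\text{tag}\\ \hline
x=(h,i,k)&u_x=u(S,i)&k\\
y=(h,k,j)&u_y=u(T,j)&M+\tau(h)-k\\
z=(h,i,j)&u_z=u(S,i)+u(T,j)&M+\tau(h)
\end{array}
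\]
Its position is $3M\cdot\text{body}+\text{tag}$, which is less than $L$. Every tag lies in $[0,3M)$, and so does the sum of an $x$-tag and a $y$-tag. Thus $\pos(x)+\pos(y)=\pos(z)$ holds if and only if the bodies add up and the tags add up.

The body of $x$ determines $S$ and $i$, and by (F2) the set $S$ determines $h$. The tag then gives $k$. The same argument applies to $y$. The body of $z$ determines $S\cup T$ and its tag determines $\tau(h)$. Together these give $h$, and then $i$ and $j$. This proves (P1).

\emph{Penalties.} Consider an arbitrary triple
\[
x=(h,i,k),\qquad y=(h',k',j),\qquad z=(h'',i'',j''),
\]
where $h=(S,T)$, $h'=(S',T')$ and $h''=(S'',T'')$. Write $\tau,\tau',\tau''$ for the numbers of these three members, and $\ds$ for the digit sum in base $q+1$. Define
\begin{align*}
\pi_1&=\ds(u_x)+\ds(u_y)-\ds(u_z),\\
\pi_2&=2\bigl(r(S)-\Delta\bigr)^2+2\,r(T')^2-\bigl(r(S''\cup T'')-\Delta\bigr)^2,\\
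\pi_3&=-2\tau k+\bigl(2\tau'k'-(\tau')^2\bigr)+(\tau'')^2.
\end{align*}
In each line, the first term depends only on $x$, the second only on $y$, and the third only on $z$. Choose a polynomially bounded integer $R$ such that $|\pi_2|,|\pi_3|\le R-1$ for all triples. By collecting terms, we can define penalties with
\[
\pen(x)+\pen(y)+\pen(z)=R^2\pi_1+R\pi_2+\pi_3.
\]
If the first nonzero number among $\pi_1,\pi_2,\pi_3$ is positive, this sum is at least $1$.

Now suppose that the positions add up, that is,
\begin{equation}\label{eq:add}
u_x+u_y=u_z\qquad\text{and}\qquad\tau''=\tau'+k-k'.
\end{equation}
We examine $\pi_1,\pi_2,\pi_3$ in order.
\begin{enumerate}
\item Each carry in the addition $u_x+u_y$ lowers the digit sum by $q$. So $\pi_1\ge0$, with equality exactly when there is no carry. In that case the nonzero digits of $u_z$ are at $S\cup T'$, so $S\cup T'=S''\cup T''$. This set has size $2\sigma$. Hence $S$ and $T'$ are disjoint, and $(S,T')$ is a pattern.
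\item Suppose $\pi_1=0$. Then $r(S''\cup T'')=r(S)+r(T')$. The identity $2v^2+2w^2-(v+w)^2=(v-w)^2$ gives
\[
\pi_2=\bigl(r(S)-r(T')-\Delta\bigr)^2\ge0.
\]
If $\pi_2=0$, then the pattern $(S,T')$ has difference $\Delta$. It shares its first set with $h$ and its second set with $h'$. By (F2) it equals both, so $h=h'$.
\item Suppose $\pi_1=\pi_2=0$. Then $\tau=\tau'$, and \eqref{eq:add} gives $k-k'=\tau''-\tau$. Therefore
\[
\pi_3=(\tau'')^2-2\tau(\tau''-\tau)-\tau^2=(\tau''-\tau)^2\ge0.
\]
If $\pi_3=0$, then $k=k'$. Moreover $h''$ and $h$ have the same union and the same number, so $h''=h$. Comparing digits in $u_x+u_y=u_z$ gives $i''=i$ and $j''=j$. The triple is matched.
\end{enumerate}
So for an unmatched triple satisfying \eqref{eq:add}, one of $\pi_1,\pi_2,\pi_3$ is nonzero, and the first such number is positive. This proves (P3). A matched triple satisfies \eqref{eq:add} without carries, and the formulas above give $\pi_1=\pi_2=\pi_3=0$. This proves (P2).

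By (P1) there are at most $3L$ elements. Each position and penalty takes polylogarithmic time to compute.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:family}]
Let $d=\binom{8s}{s}$. Each set of size $7s$ is the first set of $d$ patterns and the second set of $d$ patterns. There are $n_1d$ patterns in total, and each of the $n_0$ possible unions belongs to $n_1d/n_0$ of them.

Take a prime $P$ with $8td\le P\le16td$. Choose $\theta\in\{0,\dots,P-1\}$ uniformly at random, and let $r_e=\theta^e\bmod P$, with $r_0=1$. Say that two distinct patterns \emph{collide} if they have the same difference. The vectors $\mathbf 1_S-\mathbf 1_T\in\{0,\pm1\}^t$ of distinct patterns are distinct modulo $P$. A collision therefore makes $\theta$ a root of a nonzero polynomial of degree less than $t$ over $\mathbb F_P$. Its probability is at most $t/P\le1/(8d)$.

Call a pattern \emph{good} if
\begin{itemize}
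\item it collides with no pattern that has the same first set or the same second set, and
\item it collides with fewer than $M$ patterns that have the same union.
\end{itemize}
The first condition fails with probability at most $2d/(8d)=1/4$. The expected number of collisions in the second condition is at most $n_1/(8n_0)\le M/8$, so by Markov's inequality it fails with probability at most $1/8$. Hence, for some $\theta$, at least half of all patterns are good.

Fix such a $\theta$. All differences lie strictly between $-tP$ and $tP$. So some value $\Delta$ is the difference of at least
\[
\frac{n_1d/2}{2tP}\ge\frac{n_1}{64t^2}
\]
good patterns. Let $\F$ consist of these patterns. Then (F1) holds by construction, and the two conditions for being good give (F2) and (F3).

To find $\theta$ and $\Delta$, try every $\theta$ and count collisions by sorting. This takes $P\cdot n_1d\cdot\poly(t)\le2^{31s}\poly(t)=O(15^t)$ time.
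\end{proof}

\section{Open Problems}
\begin{itemize}
\item How short can a packing be? A packing is a degeneration of polynomial multiplication, which has rank less than $2L$. Sch\"onhage's asymptotic sum inequality \cite{Sch81} therefore gives $K(a^2b)^{\omega/3}\le2L$. So the exponent $2.4885$ cannot be lowered below the matrix multiplication exponent $\omega$, and packings cannot prove a lower bound above $3/\omega\le3/2$ for Knapsack. Can they reach $\omega$?
\item Does a near-linear scheme for Knapsack give a much faster algorithm for 3SUM or Exact Triangle? A penalty can enforce an inequality, but we do not see how it could test an equality between input numbers.
\item Is there a similar barrier for schemes that may exceed the capacity by a factor $1+\eps$? Our instances store the matrices in the low-order bits of the weights, which such a scheme is free to ignore.
\end{itemize}

\begin{thebibliography}{99}
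\small
\bibitem{ABHS19} A. Abboud, K. Bringmann, D. Hermelin, D. Shabtay. SETH-based lower bounds for Subset Sum and bicriteria path. SODA 2019.
\bibitem{AV26} J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{BCD14} D. Bremner, T. M. Chan, E. D. Demaine, J. Erickson, F. Hurtado, J. Iacono, S. Langerman, M. P\u{a}tra\c{s}cu, P. Taslakian. Necklaces, convolutions, and $X+Y$. Algorithmica, 2014.
\bibitem{BN21} K. Bringmann, V. Nakos. A fine-grained perspective on approximating Subset Sum and Partition. SODA 2021.
\bibitem{Chan18} T. M. Chan. Approximation schemes for 0-1 knapsack. SOSA 2018.
\bibitem{CIMY26} T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.
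\bibitem{CLMZ24} L. Chen, J. Lian, Y. Mao, G. Zhang. A nearly quadratic-time FPTAS for Knapsack. STOC 2024.
\bibitem{CLMZ26} L. Chen, J. Lian, Y. Mao, G. Zhang. From convolution to Knapsack approximation. arXiv:2611.22809, 2026.
\bibitem{CKSU05} H. Cohn, R. Kleinberg, B. Szegedy, C. Umans. Group-theoretic algorithms for matrix multiplication. FOCS 2005.
\bibitem{Cop97} D. Coppersmith. Rectangular matrix multiplication revisited. J. Complexity, 1997.
\bibitem{CW90} D. Coppersmith, S. Winograd. Matrix multiplication via arithmetic progressions. J. Symbolic Computation, 1990.
\bibitem{CMWW19} M. Cygan, M. Mucha, K. W\k{e}grzycki, M. W\l{}odarczyk. On problems equivalent to $(\min,+)$-convolution. ACM Trans. Algorithms, 2019.
\bibitem{IK75} O. H. Ibarra, C. E. Kim. Fast approximation algorithms for the knapsack and sum of subset problems. J. ACM, 1975.
\bibitem{KPS17} M. K\"unnemann, R. Paturi, S. Schneider. On the fine-grained complexity of one-dimensional dynamic programming. ICALP 2017.
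\bibitem{Mao24} X. Mao. $(1-\eps)$-approximation of Knapsack in nearly quadratic time. STOC 2024.
\bibitem{OpenAI26a} OpenAI. The Exponential Time Hypothesis is false. Preprint, 2026.
\bibitem{OpenAI26b} OpenAI. Preprint on the upper bound $9/4$ for the matrix multiplication exponent, 2026.
\bibitem{Sch81} A. Sch\"onhage. Partial and total matrix multiplication. SIAM J. Computing, 1981.
\bibitem{Str87} V. Strassen. Relative bilinear complexity and matrix multiplication. J. Reine Angew. Math., 1987.
\bibitem{VXXZ24} V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. New bounds for matrix multiplication: from alpha to omega. SODA 2024.
\bibitem{Zhou26} H. Zhou. Bounded Knapsack in truly subquadratic time. arXiv:2611.15792, 2026.
\bibitem{Zwi02} U. Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. J. ACM, 2002.
\end{thebibliography}

\appendix
\section{Proof of Lemma \ref{lemma:knap}}\label{app:knap}

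Shift the arrays so that their finite entries lie in $\{0,\dots,V\}$, where $V\ge1$ is polynomially bounded. Each finite entry becomes one item. We call the entry the \emph{value} of the item.

\begin{proof}[Proof of (i)]
By binary search, it suffices to decide whether the three-array minimum is at most a given $D\in\{0,\dots,3V\}$. Give the items for $A[p]$, $B[p]$ and $C[p]$ the \emph{labels}
\[
9\cdot4L+p,\qquad10\cdot4L+p,\qquad12\cdot4L+(L-p),
\]
respectively. Put $\ell=31\cdot4L+L=125L$.

Four or more labels sum to at least $144L$, and two labels sum to at most $98L$. So a set with label sum $\ell$ has exactly three items. The last terms of their labels sum to at most $3L$, so their coefficients of $4L$ sum to $31$. The only way to write $31$ as a sum of three numbers from $\{9,10,12\}$ is $9+10+12$. Hence the sets with label sum $\ell$ are exactly the triples $A[p],B[p'],C[p+p']$.

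Let $\Gamma=6V$. Give each item weight and profit $\Gamma\cdot\text{label}+\text{value}$, and let the capacity be $\Gamma\ell+D$. Since $D<\Gamma$, a feasible set has label sum at most $\ell$, and so it has at most three items.

If the three-array minimum is at most $D$, then $\opt\ge\Gamma\ell$. Otherwise no feasible set has label sum $\ell$, and
\[
\opt\le\Gamma(\ell-1)+3V=\Gamma\ell-\Gamma/2.
\]
With $\eps=1/(4\ell)$, the first case gives $\sol\ge\Gamma\ell-\Gamma/4$. So $\sol$ distinguishes the two cases.
\end{proof}

\begin{proof}[Proof of (ii)]
Give the items for $A[p]$ and $B[p]$ the profits $4L+p$ and $6L+p$, respectively. Let $\Gamma=2V+1$, and give each item weight $\Gamma\cdot\text{profit}+\text{value}$. Let $W=11\Gamma L$ and $\eps=1/(22L)$.

Fix $0\le p<L$ and put $\ell=10L+p$. A single item, or two items from $A$, has profit less than $10L$. Two items from $B$, or any three items, have profit at least $12L$. So the sets of profit exactly $\ell$ are the pairs $A[p'],B[p-p']$. Each such pair has weight less than $\Gamma(\ell+1)$, while every set of larger profit has weight at least $\Gamma(\ell+1)$.

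It follows that $(A\oplus B)[p]$ is finite if and only if $f(x)\ge\ell$ for some $x<\Gamma(\ell+1)$. In that case the least such $x$ is $\Gamma\ell+(A\oplus B)[p]$. Since $f$ takes integer values and $\eps\ell<1$, we have $f(x)\ge\ell$ if and only if $\tilde f(x)>\ell-1$. One scan over the steps of $\tilde f$ therefore gives the whole convolution.
\end{proof}

\end{document}
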